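# Jump inequalities for Fourier series on quantum tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the endpoint of the variation-norm Carleson theorem, on the usual torus and on all quantum tori. For $x\in L_2(\mathbb T^d_\theta)$ and $\lambda>0$, the polygonal partial sums of $x$ stay within distance $\lambda$, in operator norm, of a sequence whose total variation in $L_1$ is at most $C\|x\|_2^2/\lambda$. The order in $\lambda$ is sharp, and the exponent $2$ cannot be lowered. A weak type $(2,2)$ estimate for the $r$-variation follows for every $r>2$. The inequality appears to be new even for scalar functions. For those we obtain $\|\lambda\sqrt{N_\lambda f}\|_p\le C_p\|f\|_p$ in the exact range $2\le p<\infty$, where $N_\lambda f$ counts the $\lambda$-jumps of the partial sums.

## 0. Introduction

Chen, Xu and Yin [CXY] began the harmonic analysis of quantum tori, and Xiong, Xu and Yin [XXY] built their function spaces. Some of the questions raised in [XXY] have since been answered [Mo, STTZ]. The obstacle which that paper singles out is of a more basic kind: operators have no values at points, so that pointwise suprema make no sense. This is felt most in the study of Fourier series. The published pointwise results known to us concern summation methods [CXY, HWW, La], and not the partial sums themselves.

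For scalar functions, Carleson's theorem [Ca] has a quantitative form due to Oberlin, Seeger, Tao, Thiele and Wright [OSTTW]. The $r$-variation of the partial sums is bounded on $L_p$ when $r>2$ and $r'<p<\infty$, and it is unbounded when $r=2$. For martingales and ergodic averages, the missing case $r=2$ is replaced by a stronger statement, the *jump inequality* [PX, Bo, JSW, MSZ]. To our knowledge this endpoint has not been proved for Fourier series. We prove it here, in a form which does not refer to points and which holds on every quantum torus.

We need some notation. Let $d\ge1$, and let $\Omega=\{\xi\in\mathbb R^d:\xi\cdot u_i\le1,\ 1\le i\le F\}$ be a bounded polytope, for instance the cube. Put $|\xi|_\Omega=\max_i\xi\cdot u_i$ and
$$S_Rx=\sum_{|m|_\Omega\le R}\widehat x(m)U^m .$$
Let $0=R_1<R_2<\cdots$ be the values of $|m|_\Omega$ on $\mathbb Z^d$, and let $\mathbf Sx=(0,S_{R_1}x,S_{R_2}x,\dots)$. For a sequence $\mathbf x=(x_n)_{n\ge0}$ with $x_0=0$, its *truncated variation* is
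$$\operatorname{Var}_\lambda(\mathbf x)=\inf\Big\{\sum_{n\ge1}\|y_n-y_{n-1}\|_1:\ y_0=0,\ \sup_n\|x_n-y_n\|_\infty\le\lambda\Big\}.$$
This is a form of the K-functional by which Pisier and Xu [PX] measure jumps. Our results fall into three groups.

**The jump inequality.** The main result is the following.

**Theorem A.** *Let $2\le p\le3$. For every $\theta$, every $x\in L_p(\mathbb T^d_\theta)$ and every $\lambda>0$,*
$$\operatorname{Var}_\lambda(\mathbf Sx)\le C\lambda^{1-p}\|x\|_p^p ,$$
*where $C$ depends only on $F$.*

The principal case is $p=2$. The inequality is then reversed by the Dirichlet kernel, and it fails for $p<2$.

**Variation and convergence.** Theorem A yields a weak type $(2,2)$ inequality for the $r$-variation, $r>2$, and a strong variational inequality in $L_p$ for $2<p<3$. It gives bilateral almost uniform convergence on $L_2$ with no density argument, and a rate of convergence on the Sobolev spaces $H_2^\alpha(\mathbb T^d_\theta)$.

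**The commutative case.** For $f\in L_1(\mathbb T)$, let $N_\lambda f(t)$ be the supremum of the cardinalities of families of disjoint finite intervals $I\subset\mathbb Z$ with $|\sum_{k\in I}\widehat f(k)e^{ikt}|>\lambda$. The usual partial sums have at most $N_{\lambda/2}f$ jumps of size greater than $\lambda$.

**Theorem B.** *For $2\le p<\infty$,*
$$\sup_{\lambda>0}\big\|\lambda\sqrt{N_\lambda f}\big\|_p\le C_p\|f\|_p .$$
*This is false for $1<p<2$.*

By the interpolation lemma of [JSW], Theorem B contains the theorem of [OSTTW] for $p>2$. The $2$-variation itself grows like the square root of the logarithm of the degree [LL]. Banach space valued Carleson theorems [HL, AU, CJOW] measure the partial sums in $L_p$-norms, and give no control in operator norm.

The proof reduces Theorem A to a statement on triangular truncations of finite matrices. Its starting point is the recent $L_3$ bound for the triangular Hilbert transform [OAI]. That this transform contains Carleson's operator was pointed out in [KTZ]. The energy $\operatorname{tr}P^{3/2}$, the mixed trace inequality and the heat flow of Sections 2.1 and 2.2 are due to [OAI]; we adapt them to matrices and include proofs. The variation studied in [OAI] is in the truncation radius, whereas ours is in the frequency.

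The new ingredients are a stability estimate for the energy (Section 2.3) and two stopping algorithms in the spirit of Cuculescu [Cu] (Section 3). The algorithms modify the data from scale to scale, so that the cubic energy only sees bounded blocks and becomes quadratic. Each modification has small rank, and its effect on the energy is paid for by a loss of mass. No logarithm is lost.

We do not know whether Theorem A holds for $p>3$, and we prove nothing about convergence for $p<2$. Throughout, $A\lesssim B$ means $A\le CB$, with $C$ independent of $\theta$, of the sizes of the matrices, and of the data.

## 1. Preliminaries

This section fixes notation and records a few elementary facts.

### 1.1. Quantum tori

Let $\theta$ be a real skew symmetric $d\times d$ matrix. The von Neumann algebra $\mathbb T^d_\theta$ is generated by unitaries with $U_kU_j=e^{2\pi i\theta_{kj}}U_jU_k$, and it carries a faithful normal tracial state $\tau$. The monomials $U^m=U_1^{m_1}\cdots U_d^{m_d}$ form an orthonormal basis of $L_2(\mathbb T^d_\theta)$, and $\widehat x(m)=\tau((U^m)^*x)$. For $d=1$ we get $L_\infty(\mathbb T)$.

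A family $x_R$ converges to $x$ *bilaterally almost uniformly* (b.a.u.) if for each $\varepsilon>0$ there is a projection $e$ with $\tau(1-e)\le\varepsilon$ and $\|e(x_R-x)e\|_\infty\to0$.

### 1.2. Truncated variation

We use $\operatorname{Var}_\lambda$ on $\mathbb T^d_\theta$ and on matrix algebras. The latter carry the usual trace $\operatorname{tr}$ and the Schatten norms. Clearly
$$\operatorname{Var}_{\lambda+\mu}(\mathbf x+\mathbf x')\le\operatorname{Var}_\lambda(\mathbf x)+\operatorname{Var}_\mu(\mathbf x').\tag{1.1}$$
The truncated variation does not increase if terms are deleted or repeated, or if we apply a linear map which is contractive on $L_1$ and $L_\infty$.

### 1.3. Schur multipliers

Let $H$ be a Hermitian operator on a finite dimensional space $\mathcal H$, with spectral projections $1_I(H)$, and $1_h(H)$ for a single point $h$. For a function $\varphi$ on $\mathbb R$ put
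$$\varphi[x]=\sum_{h,h'}\varphi(h-h')\,1_h(H)\,x\,1_{h'}(H).$$
The *frequencies* of $x$ are the numbers $h-h'$ for which $1_h(H)x1_{h'}(H)\ne0$. If $\varphi$ is the indicator of a half-line with endpoint $0$, this map is a triangular truncation. It is then bounded on the Schatten classes, uniformly for $2\le p\le3$ [GK].

**Lemma 1.1.** *Let $\varphi$ be a Schwartz function, and let the frequencies of $x$ lie in $[\eta-\ell,\eta+\ell]$. For $u\in\mathbb R$ and $q\in\{1,\infty\}$,*
$$\big\|\varphi\big(\tfrac{u-\cdot}{\ell}\big)[x]\big\|_q\le C_\varphi\Big(1+\frac{|u-\eta|}{\ell}\Big)^{-2}\|x\|_q .$$

*Proof.* Multiply the symbol by a smooth cutoff adapted to $[\eta-\ell,\eta+\ell]$. The Fourier transform of the product has $L_1$-norm at most $C_\varphi(1+|u-\eta|/\ell)^{-2}$. It remains to note that $e^{it\,\cdot}[x]=e^{itH}xe^{-itH}$. ∎

## 2. A trilinear estimate

In this section we bound a trilinear form by the derivative of an energy. We then show that the energy is stable under perturbations of small trace norm. Indices $v,w$ run over $\mathbb Z/3\mathbb Z$.

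### 2.1. Matrix inequalities

Let $P\ge0$ have eigenvalues $p_i$, and write a Hermitian matrix $K$ in an eigenbasis of $P$. With the convention $0/0=0$, put
$$\Phi(P)=\operatorname{tr}P^{3/2},\qquad b_P(K)=\frac32\sum_{i,j}\frac{|K_{ij}|^2}{\sqrt{p_i}+\sqrt{p_j}} .$$
On positive matrices with a fixed support, $b_P$ is the Hessian of $\Phi$. The first derivative of $\Phi$ is $K\mapsto\frac32\operatorname{tr}(\sqrt PK)$, so
$$|\Phi(P)-\Phi(P')|\le\tfrac32\max(\|P\|_\infty,\|P'\|_\infty)^{1/2}\,\|P-P'\|_1.\tag{2.1}$$

**Lemma 2.1.** *(i) If $P\le cP'$, then $b_{P'}\le\sqrt c\,b_P$.*

*(ii) If $\mathbb E$ takes the block diagonal part, then $b_{\mathbb EP}(\mathbb EK)\le b_P(K)$.*

*Proof.* Completing the square gives
$$b_P(K)=3\sup_{X=X^*}\{\operatorname{tr}(KX)-\operatorname{tr}(\sqrt PX^2)\}.$$
Part (i) follows because the square root is operator monotone. For (ii), restrict the supremum to block diagonal $X$ and use $\mathbb E\sqrt P\le\sqrt{\mathbb EP}$. ∎

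Given maps $W_v$ from a space indexed by $v+1$ to a space indexed by $v$, form the rows $X_v=[\,W_v\ \ W_{v-1}^*\,]$.

**Lemma 2.2** ([OAI]). *If the $D_v$ are Hermitian and $\|D_v\|_\infty\le\delta$, then*
$$|\operatorname{tr}(D_0W_0D_1W_1D_2W_2)|\le2\delta\sum_v b_{X_v^*X_v}(X_v^*D_vX_v).$$

*Proof.* Multiplying $W_0$ by a scalar of modulus one does not change the right-hand side. So we may assume that the trace $\kappa$ on the left is nonnegative.

Let $W$ be the Hermitian $3\times3$ block matrix with zero diagonal and $W_v$ in position $(v,v+1)$. Let $D=\operatorname{diag}(D_v)$. Then $\operatorname{tr}(DW)^3=6\kappa$. If $\pi_v$ is the projection onto the $v$-th block, then $X_v^*X_v$ and $X_v^*D_vX_v$ are $W\pi_vW\le W^2$ and $W\pi_vDW$, after extension by zero. By Lemma 2.1(i), the sum in the statement is at least $\frac13b_{W^2}(WDW)$.

Choose an eigenbasis $(e_i)$ of $W$ in which the moduli $q_i$ of the eigenvalues are nonincreasing. Then
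$$b_{W^2}(WDW)=\frac32\sum_{i,j}\frac{q_i^2q_j^2}{q_i+q_j}|D_{ij}|^2\ge\frac34\Sigma,\qquad \Sigma=\sum_{i\le j}q_iq_j^2|D_{ij}|^2 .$$
Let $\Pi_i$ project onto the span of the $e_j$, $j\ge i$. The difference $\operatorname{tr}(\Pi_iDW)^3-\operatorname{tr}(\Pi_{i+1}DW)^3$ is a sum of three terms of the form
$$\pm q_i\langle D\,\Pi WDe_i,\Pi'WDe_i\rangle,\qquad\Pi,\Pi'\in\{\Pi_i,\Pi_{i+1}\}.$$
Each has modulus at most $\delta q_i\sum_{j\ge i}q_j^2|D_{ij}|^2$. Summing over $i$ gives $6\kappa\le3\delta\Sigma$, which proves the lemma. ∎

### 2.2. The heat flow

Let $H_v$ be Hermitian operators on finite dimensional spaces $\mathcal H_v$. Let $\mathbf A=(A_0,A_1,A_2)$, with $A_v:\mathcal H_{v+1}\to\mathcal H_v$. Put $\psi(u)=c\,u^3e^{-9u^2/8}$, where $c$ is chosen so that $\int_0^\infty\psi(u)\frac{du}u=1$. For $\ell>0$ define
$$\Lambda_\ell(\mathbf A)=\sum_{h_0,h_1,h_2}\psi\Big(\frac{h_0+h_1+h_2}{\ell}\Big)\operatorname{tr}\big(1_{h_0}(H_0)A_0\,1_{h_1}(H_1)A_1\,1_{h_2}(H_2)A_2\big).$$

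Introduce the kernels
$$F_v(u,u')=e^{i(u+u')H_v}A_v\,e^{iuH_{v+1}} .$$
They satisfy
$$\operatorname{tr}\big(F_0(u_0,u_1)F_1(u_1,u_2)F_2(u_2,u_0)\big)=\operatorname{tr}\big(e^{iuH_0}A_0e^{iuH_1}A_1e^{iuH_2}A_2\big),\qquad u=u_0+u_1+u_2.\tag{2.2}$$
Let $g_\sigma$ be the centered Gaussian density of variance $\sigma$. Given centers $t\in\mathbb R^3$ and variances $\sigma\in\mathbb R_+^3$, put $\rho_v=g_{\sigma_v}(\cdot-t_v)$. Let $W_v:L_2(\mathbb R;\mathcal H_{v+1})\to L_2(\mathbb R;\mathcal H_v)$ be the finite rank operator with kernel
$$\rho_v(u)^{1/2}F_v(u,u')\rho_{v+1}(u')^{1/2}.$$
With $X_v$ as above, set
$$\mathcal E_v(t,\sigma)=\Phi(X_v^*X_v)=\Phi(X_vX_v^*).$$
Let $\alpha^{(w)}$ be the triple with entry $3/4$ in place $w$ and $1$ elsewhere. The *energy* of $\mathbf A$ at scale $\ell$ is
$$\mathcal E(\ell,\mathbf A)=\sum_{v,w}\mathcal E_v(0,\ell^{-2}\alpha^{(w)}).$$

**Proposition 2.3.** *The energy is smooth in $\ell$, and $|\Lambda_\ell(\mathbf A)|\lesssim\ell\,\partial_\ell\mathcal E(\ell,\mathbf A)$.*

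*Proof. Step 1: reduction to matrices.* For some finite set $\Xi\subset\mathbb R$ we can write
$$F_v(u,u')=\sum_{\xi,\xi'\in\Xi}e^{i\xi u}\,\mathsf F_v^{\xi\xi'}\,e^{-i\xi'u'} .$$
Regard $\mathsf F_v$ as a block matrix. For an integrable $\rho$, let $G[\rho]=(\int e^{i(\xi'-\xi)u}\rho(u)\,du)_{\xi,\xi'}$, acting on $\mathbb C^\Xi\otimes\mathcal H_v$. The matrices $G_v=G[\rho_v]$ are positive definite, and $2\partial_{\sigma_v}G_v=\partial_{t_v}^2G_v$. After isometric identification of the spans of the functions $\rho_v^{1/2}e^{i\xi u}$, we have $W_v=G_v^{1/2}\mathsf F_vG_{v+1}^{1/2}$.

Write $\mathsf F_{v,v+1}=\mathsf F_v$ and $\mathsf F_{v,v-1}=\mathsf F_{v-1}^*$. Then
$$T_v:=X_v^*X_v=\mathsf X_v^*G_v\mathsf X_v,\qquad \mathsf X_v=[\mathsf F_{vw}G_w^{1/2}]_{w\ne v},$$
$$T_v':=X_vX_v^*=\sum_{w\ne v}T'_{vw},\qquad T'_{vw}=G_v^{1/2}\mathsf F_{vw}G_w\mathsf F_{vw}^*G_v^{1/2}.$$
These matrices have constant rank, so $\mathcal E_v$ is smooth. The support of $T_v$ does not depend on $G_v$, and that of $T'_v$ does not depend on $G_{v\pm1}$.

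*Step 2: invariance.* Suppose $s_0+s_1+s_2=0$, and let $O_v=e^{is_{v-1}H_v}$. Then
$$F_v(u+s_v,u'+s_{v+1})=O_v^*F_v(u,u')O_{v+1}.$$
Hence $\mathcal E_v$ depends on $t$ only through $t_0+t_1+t_2$. All its second derivatives in $t$ are therefore equal to a single number $\zeta_v$.

*Step 3: dissipation.* For $w\neq v$ put
$$\beta_v=b_{T_v}(\partial_{t_v}T_v),\qquad\beta_{vw}=b_{T_v'}(\partial_{t_w}T'_{vw}).$$
The matrix $T_v$ is linear in $G_v$, and $T'_v$ is linear in $(G_{v+1},G_{v-1})$. The chain rule and the heat equation give
$$2\partial_{\sigma_v}\mathcal E_v=\zeta_v-\beta_v,\qquad2\partial_{\sigma_w}\mathcal E_v=\zeta_v-\beta_{vw}\quad(w\ne v).$$
Since $\partial_{t_{v+1}}\partial_{t_{v-1}}T'_v=0$, the number $\zeta_v$ is the polarization of $b_{T_v'}$ at the two first derivatives of $T_v'$. Thus $\zeta_v\le\frac12\sum_{w\ne v}\beta_{vw}$.

The diagonal blocks of $T_w$ are the matrices $T'_{vw}$ with $v\ne w$, and $T'_{vw}\le T_v'$. So Lemma 2.1 gives $\sum_{v\ne w}\beta_{vw}\le\beta_w$.

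Now let $\sigma=s\alpha$, where $\alpha$ is one of the triples $\alpha^{(w)}$. The sum of its entries is $11/4$, and we obtain
$$2\partial_s\sum_v\mathcal E_v\le\sum_w\Big(\big(\tfrac{11}8-\alpha_w\big)\sum_{v\ne w}\beta_{vw}-\alpha_w\beta_w\Big)\le\sum_w\big(\tfrac{11}8-2\alpha_w\big)\beta_w\le-\frac18\sum_w\beta_w.\tag{2.3}$$

*Step 4: the form.* Let $s=\ell^{-2}$, $t=0$ and $\sigma=(s,s,s)$. Put
$$D_v=G_v^{-1/2}G[g'_{3s/4}]G_v^{-1/2}.$$
Since $|g'_{3s/4}|\lesssim s^{-1/2}g_s$, we have $\|D_v\|_\infty\lesssim s^{-1/2}$.

The trace $\operatorname{tr}(D_0W_0D_1W_1D_2W_2)$ is the integral of (2.2) against $\prod_vg'_{3s/4}(u_v)$. The threefold convolution of $g'_{3s/4}$ is $g'''_{9s/4}$. So this trace equals a constant times $s^{-3/2}\Lambda_\ell(\mathbf A)$.

Let $\widetilde T_v$ and $\widetilde\beta_v$ be $T_v$ and $\beta_v$ computed with the variances $s\alpha^{(v)}$. Then $X_v^*D_vX_v=-\partial_{t_v}\widetilde T_v$ and $\widetilde T_v\le2T_v$. Lemma 2.2, Lemma 2.1(i) and (2.3) give
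$$|\Lambda_\ell(\mathbf A)|\lesssim s\sum_v\widetilde\beta_v\lesssim-s\,\partial_s\mathcal E=\tfrac12\ell\,\partial_\ell\mathcal E .\qquad∎$$

### 2.3. Size and stability of the energy

Let $\mathcal D_j$ be the set of intervals $[n2^j,(n+1)2^j)$, $n\in\mathbb Z$. The *$j$-pieces* of $\mathbf A$ are the operators
$$A_0\,1_\omega(H_1),\qquad1_\omega(H_1)\,A_1,\qquad1_\omega(H_2)\,A_2\,1_{\omega'}(H_0)\qquad(\omega,\omega'\in\mathcal D_j).$$
Let $|\mathbf A|_{j,\infty}$ be the largest of their operator norms, and $|\mathbf A|_{j,1}$ the sum of their trace norms. Note that $A_0$ and $A_1$ are cut on one side only. This is essential in Section 3.

**Proposition 2.4.** *Let $2^j\le\ell\le2^{j+1}$, and suppose that $|\mathbf A|_{j,\infty}\le7$ and $|\mathbf A'|_{j,\infty}\le7$. Then*
$$\mathcal E(\ell,\mathbf A)\lesssim\|A_0\|_2^2+\|A_1\|_2^2+\min(\|A_2\|_2^2,\|A_2\|_3^3),\tag{2.4}$$
$$|\mathcal E(\ell,\mathbf A)-\mathcal E(\ell,\mathbf A')|\lesssim|\mathbf A-\mathbf A'|_{j,1}.\tag{2.5}$$

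*Proof.* Put $L=2^j$. For any of the variances $\sigma$ which occur, let $\phi_h(u)=g_\sigma(u)^{1/2}e^{ihu}$. If $h\in\omega=[nL,(n+1)L)$, Taylor's formula gives
$$\phi_h=\sum_{k\ge0}c_k(h)\,\phi_{k,\omega},\qquad c_k(h)=\Big(\frac{i(h-nL)}L\Big)^k,\qquad\phi_{k,\omega}(u)=\frac{(Lu)^k}{k!}\phi_{nL}(u).$$
Here $|c_k|\le1$. Moreover
$$(Lu)^{2k}g_\sigma(u)\lesssim4^kk!\,L\,e^{-(Lu)^2/4}.$$
Apply Parseval's identity on each period of length $2\pi/L$. It shows that the map $\ell_2(\mathcal D_j)\to L_2(\mathbb R)$, $e_\omega\mapsto\phi_{k,\omega}$, has norm $\lesssim2^k/\sqrt{k!}$. These norms are summable in $k$.

Up to a unitary multiplication operator,
$$W_2=\sum_{h_2,h_0}|\phi_{h_0}\rangle\langle\overline{\phi_{h_2}}|\otimes1_{h_2}(H_2)A_21_{h_0}(H_0).$$
Expand both vectors. Then $W_2$ is a sum over $(k,k')$ of operators which factor, with summable norms, through
$$\sum_{\omega,\omega'}e_{\omega',\omega}\otimes1_\omega(H_2)A_21_{\omega'}(H_0).$$
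This operator is the direct sum of the pieces of $A_2$. Therefore $\|W_2\|_q\lesssim|\mathbf A|_{j,q}$ for $q=1,\infty$.

For $W_0$ and $W_1$ we freeze the variable $u_1=u$. Let $W_0(u):\mathcal H_1\to L_2(\mathbb R;\mathcal H_0)$ have kernel $\rho_0(\cdot)^{1/2}F_0(\cdot,u)$. Let $W_1(u):L_2(\mathbb R;\mathcal H_2)\to\mathcal H_1$ have kernel $F_1(u,\cdot)\rho_2(\cdot)^{1/2}$. Up to unitaries, $W_0(u)$ and $W_1(u)^*$ are
$$\sum_h\phi_h\otimes A_01_h(H_1)\qquad\text{and}\qquad\sum_h\overline{\phi_h}\otimes A_1^*1_h(H_1).$$
The same expansion gives, uniformly in $u$,
$$\|W_0(u)\|_q+\|W_1(u)\|_q\lesssim|\mathbf A|_{j,q},\qquad q=1,\infty .$$

The energies $\mathcal E_0,\mathcal E_2,\mathcal E_1$ are, respectively, the values of $\Phi$ at
$$W_2^*W_2+\int W_0(u)W_0(u)^*\rho_1(u)\,du,\qquad W_2W_2^*+\int W_1(u)^*W_1(u)\rho_1(u)\,du,$$
$$\int[\,W_1(u)\ \ W_0(u)^*\,]^*\,[\,W_1(u)\ \ W_0(u)^*\,]\,\rho_1(u)\,du .$$
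By the bounds with $q=\infty$, these operators have norm $\lesssim1$. Now apply the bounds with $q=1$ to $\mathbf A-\mathbf A'$. They show that replacing $\mathbf A$ by $\mathbf A'$ changes the three operators by $\lesssim|\mathbf A-\mathbf A'|_{j,1}$ in trace norm. So (2.5) follows from (2.1).

Finally, $\mathcal E_v\le(\|W_v\|_3+\|W_{v-1}\|_3)^3$. We have $\|W_v\|_2=\|A_v\|_2$ and $\|W_v\|_\infty\lesssim1$, so $\|W_v\|_3^3\lesssim\|A_v\|_2^2$. We also have $\|W_v\|_\infty\le\|A_v\|_\infty$, so $\|W_v\|_3\le\|A_v\|_3$ by interpolation. This proves (2.4). ∎

## 3. Triangular truncations

This section contains the matrix form of Theorem A, which is the heart of the paper. We keep the notation of Section 1.3.

**Theorem 3.1.** *Let $H$ be Hermitian, let $x$ be a matrix of the same size, and let $r_1<r_2<\cdots$. Put $x_0=0$ and $x_n=1_{(-\infty,r_n]}[x]$. Then, for $2\le p\le3$ and $\lambda>0$,*
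$$\operatorname{Var}_\lambda\big((x_n)\big)\le C\lambda^{1-p}\|x\|_p^p ,$$
*with an absolute constant $C$.*

We prove a dual statement. Let $Y=\sum_sY_s\delta_s$ be a finitely supported measure on $\mathbb R$ whose values are Hermitian matrices. Call it *admissible* if $Y(\mathbb R)=0$ and $\|Y(I)\|_\infty\le2$ for every interval $I$. Its *mass* is $M=\sum_s\|Y_s\|_1$.

**Proposition 3.2.** *For admissible $Y$ and $2\le p\le3$,*
$$\Big|\sum_s\operatorname{tr}\big(Y_s\,\operatorname{sgn}(s-\cdot)[x]\big)\Big|\lesssim M+\|x\|_p^p .$$

The proof requires two decompositions. Fix integers $j_0<j_1$, with $j_0$ so small that each interval of $\mathcal D_{j_0}$ contains at most one atom of $Y$.

### 3.1. Decomposition of the matrix

For $Q=\omega\times\omega'$ with $\omega,\omega'\in\mathcal D_j$, call $x_Q=1_\omega(-H)\,x\,1_{\omega'}(H)$ a *$j$-block* of $x$.

**Lemma 3.3.** *There are matrices $E_Q$, each supported in its block $Q$, with $\sum_Q\|E_Q\|_1\le\|x\|_2^2$ and the following property. For $j_0\le j\le j_1$, the matrix*
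$$x^{(j)}=x-\sum_{j_0\le i\le j}\ \sum_{Q\in\mathcal D_i\times\mathcal D_i}E_Q$$
*has $j$-blocks of norm at most $1$, and $\|x^{(j)}\|_2\le\|x\|_2$. If $\|x\|_\infty\le1$, then all the $E_Q$ vanish.*

*Proof.* Start from $x^{(j_0-1)}=x$. For a $j$-block $B=x_Q^{(j-1)}$, put $E_Q=B\,1_{(1,\infty)}(|B|)$. Then $\|B-E_Q\|_\infty\le1$, and
$$\|E_Q\|_1\le\|E_Q\|_2^2=\|B\|_2^2-\|B-E_Q\|_2^2 .$$
Summing over $Q$ and $j$, the right-hand side telescopes. ∎

### 3.2. Decomposition of the measure

An admissible measure has bounded values on intervals, but its variation on an interval may be large. The next lemma removes the excess by corrections of small rank.

**Lemma 3.4.** *There exist*

- *a finite dimensional space $\mathcal H_1$, with a Hermitian operator $H_1$ and a Hermitian unitary $\epsilon$ commuting with $H_1$,*
- *maps $a_j:\mathcal H_1\to\mathcal H$ for $j_0\le j\le j_1$,*
- *integers $n_\omega\ge0$ for $\omega\in\mathcal D_j$ and $j_0<j\le j_1$, with $\sum_\omega n_\omega\le M/8$,*

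*such that the measures $Y^{(j)}(I)=a_j\,\epsilon\,1_I(H_1)\,a_j^*$ satisfy $Y^{(j_0)}=Y$ and the following conditions.*

*(i) $\|a_j\|_2^2\le M$, and $\|a_j1_\omega(H_1)\|_\infty^2\le20$ for $\omega\in\mathcal D_j$.*

*(ii) $\|(a_j-a_{j-1})1_\omega(H_1)\|_1\lesssim n_\omega$ for $\omega\in\mathcal D_j$.*

*(iii) Let $\sigma_\omega$ be the restriction of $Y^{(j-1)}-Y^{(j)}$ to $\omega\in\mathcal D_j$. Then $\sigma_\omega(\mathbb R)=0$, and $\|\sigma_\omega(I)\|_1\lesssim n_\omega$ for every interval $I$.*

*Proof.* To begin, take one copy of $\mathcal H$ for each atom $s$. On this copy put $H_1=s$, $a_{j_0}=|Y_s|^{1/2}$ and $\epsilon=\operatorname{sgn}Y_s$, with $\epsilon=1$ on the kernel of $Y_s$. Then (i) holds for $j=j_0$. The construction will preserve the identity $Y^{(j)}(\omega)=Y(\omega)$ for all dyadic intervals $\omega$ of length at least $2^j$.

Suppose that $a_{j-1}$ has been constructed, and let $\omega\in\mathcal D_j$. Put
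$$\mu=a_{j-1}1_\omega(H_1)a_{j-1}^*,\qquad e=1_{(16,\infty)}(\mu),\qquad n_\omega=\operatorname{tr}e .$$
By (i) for the two halves of $\omega$, we have $\mu\le40$. The Hermitian matrix
$$c=Y(\omega)-(1-e)Y(\omega)(1-e)$$
has norm at most $4$ and rank at most $2n_\omega$.

On the range of $1_\omega(H_1)$, define $a_j=(1-e)a_{j-1}$. If $c\neq0$, adjoin to $\mathcal H_1$ a new copy of $\mathcal H$. On this copy let $H_1$ be the left endpoint $s_\omega$ of $\omega$, and put $a_j=|c|^{1/2}$ and $\epsilon=\operatorname{sgn}c$, again with $\epsilon=1$ on the kernel. The earlier maps are extended by zero.

We have $Y^{(j)}(\omega)=(1-e)Y(\omega)(1-e)+c=Y(\omega)$. Also
$$a_j1_\omega(H_1)a_j^*=(1-e)\mu(1-e)+|c|\le20 .$$
The trace of this matrix is at most $\operatorname{tr}\mu-16n_\omega+8n_\omega$. Summing over $\omega$ and $j$ gives (i) and $8\sum n_\omega\le M$.

The operator in (ii) has rank at most $3n_\omega$ and bounded norm. For (iii), note that
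$$\sigma_\omega(I)=B-(1-e)B(1-e)=eB+(1-e)Be,\qquad B=Y^{(j-1)}(I\cap\omega)-1_I(s_\omega)Y(\omega).$$
Since $\|B\|_\infty\le42$, the trace norm of $\sigma_\omega(I)$ is at most $84n_\omega$. ∎

### 3.3. Proofs of the main estimates

*Proof of Proposition 3.2.* We prove the bound $M+\|x\|_2^2$ for all $x$, and the bound $M+\|x\|_3^3$ when $\|x\|_\infty\le1$. Splitting $x$ according to whether its singular values exceed $1$ then gives the proposition.

Let
$$\Lambda_\ell(Y,x)=\sum_s\operatorname{tr}\Big(Y_s\,\psi\big(\tfrac{s-\cdot}\ell\big)[x]\Big),\qquad\Theta(u)=\int_0^u\psi(v)\frac{dv}v .$$
The derivative $\Theta'$ is a Schwartz function, and
$$\int_{L}^{L'}\psi(\eta/\ell)\frac{d\ell}\ell=\Theta(\eta/L)-\Theta(\eta/L').$$
This tends to $\operatorname{sgn}\eta$ as $L\to0$ and $L'\to\infty$. It therefore suffices to bound $\int_{2^{j_0}}^{2^{j_1}}\Lambda_\ell(Y,x)\frac{d\ell}\ell$ uniformly in $j_0$ and $j_1$.

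For $2^j\le\ell<2^{j+1}$ write
$$\Lambda_\ell(Y,x)=\Lambda_\ell(Y,x-x^{(j)})+\Lambda_\ell(Y-Y^{(j)},x^{(j)})+\Lambda_\ell(Y^{(j)},x^{(j)}).$$
Call the three resulting integrals I, II and III. For a measure $\sigma$ with $\sigma(\mathbb R)=0$ we will use summation by parts:
$$\sum_s\sigma_s\,\varphi(s)=-\int\sigma\big((-\infty,u]\big)\,\varphi'(u)\,du.\tag{3.1}$$

*The term* I. A matrix $E_Q$ of generation $i$ is present at all scales $2^i\le\ell<2^{j_1}$. Its contribution is the difference of the values at $L=2^i$ and $L=2^{j_1}$ of
$$\sum_s\operatorname{tr}\Big(Y_s\,\Theta\big(\tfrac{s-\cdot}L\big)[E_Q]\Big)=-\int\operatorname{tr}\Big(Y\big((-\infty,u]\big)\,\Theta'\big(\tfrac{u-\cdot}L\big)[E_Q]\Big)\frac{du}L .$$
The frequencies of $E_Q$ lie in an interval of length $2^{i+1}\le2L$. By Lemma 1.1 with $q=1$ and the admissibility of $Y$, this expression is $\lesssim\|E_Q\|_1$. Thus $|\mathrm I|\lesssim\sum_Q\|E_Q\|_1$.

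*The term* II. Group the $j$-blocks $\omega\times\omega'$ of $x^{(j)}$ according to the interval $\omega+\omega'$. Each group is a direct sum of blocks, so it has norm at most $1$. Its frequencies lie within $2^j$ of a multiple of $2^j$, and different groups correspond to different multiples. Lemma 1.1 with $q=\infty$ gives
$$\sup_u\big\|\psi'\big(\tfrac{u-\cdot}\ell\big)[x^{(j)}]\big\|_\infty\lesssim1\qquad(2^j\le\ell<2^{j+1}).$$
The measure $Y-Y^{(j)}$ is the sum of the $\sigma_\omega$ with $2^{j_0}<|\omega|\le2^j$. The primitive of $\sigma_\omega$ is supported in $\omega$. So (3.1) and Lemma 3.4(iii) give
$$|\Lambda_\ell(\sigma_\omega,x^{(j)})|\lesssim\frac{|\omega|}\ell\,n_\omega .$$
Integrating over $\ell\ge|\omega|$, we get $|\mathrm{II}|\lesssim\sum n_\omega\lesssim M$.

*The term* III. In Section 2 take $H_0=H$ and $H_2=-H$, with $H_1$ as in Lemma 3.4. Put
$$\mathbf A_j=(a_j,\ \epsilon a_j^*,\ x^{(j)}).$$
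Then $\Lambda_\ell(Y^{(j)},x^{(j)})=\Lambda_\ell(\mathbf A_j)$. By Proposition 2.3 and the positivity of the energy,
$$|\mathrm{III}|\lesssim\sum_{j_0\le j<j_1}\big(\mathcal E(2^{j+1},\mathbf A_j)-\mathcal E(2^j,\mathbf A_j)\big)\le\mathcal E(2^{j_1},\mathbf A_{j_1-1})+\sum_{j_0<j<j_1}\big|\mathcal E(2^j,\mathbf A_{j-1})-\mathcal E(2^j,\mathbf A_j)\big| .$$
The $j$-pieces of both $\mathbf A_j$ and $\mathbf A_{j-1}$ have norm at most $\sqrt{40}<7$. By (2.5) and Lemma 3.4(ii), the last sum is
$$\lesssim\sum_\omega n_\omega+\sum_Q\|E_Q\|_1 .$$
By (2.4), the first term is
$$\lesssim M+\min\big(\|x^{(j_1-1)}\|_2^2,\ \|x^{(j_1-1)}\|_3^3\big).$$

Lemma 3.3 now gives both announced bounds. ∎

*Proof of Theorem 3.1.* We may assume that $r_1<\dots<r_L$ are all the differences of eigenvalues of $H$, and that the sequence stops at $x_L$.

Let $Z_1,\dots,Z_L$ range over the contractions. Put $Z_0=Z_{L+1}=0$ and $Y_n=Z_n-Z_{n+1}$. If $y_0=0$, then
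$$\sum_{n\ge1}\operatorname{tr}Z_n(y_n-y_{n-1})=\sum_{n\ge1}\operatorname{tr}Y_ny_n .$$
So the minimax theorem gives
$$\operatorname{Var}_\lambda\big((x_n)\big)=\sup_Z\Big\{\operatorname{Re}\sum_{n\ge1}\operatorname{tr}(Y_nx_n)-\lambda\sum_{n\ge1}\|Y_n\|_1\Big\}.\tag{3.2}$$

Choose points $s_0<r_1<s_1<\dots<r_L<s_L$, and let $Y=\sum_{n=0}^LY_n\delta_{s_n}$. The real and imaginary parts of $Y$ are admissible, with mass at most $2\sum_{n\ge1}\|Y_n\|_1$. Moreover $\operatorname{sgn}(s_n-\cdot)[x]=2x_n-x$ and $Y(\mathbb R)=0$. Proposition 3.2, applied to $x/t$, gives
$$\Big|\sum_{n\ge1}\operatorname{tr}(Y_nx_n)\Big|\le C_0\Big(t\sum_{n\ge1}\|Y_n\|_1+t^{1-p}\|x\|_p^p\Big),\qquad t>0 .$$
Take $t=\lambda/C_0$ and insert this in (3.2). ∎

## 4. Fourier series on quantum tori

We now transfer Theorem 3.1 to $\mathbb T^d_\theta$, derive its consequences, and show that it is sharp.

### 4.1. Transference

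We use the transference of Neuwirth and Ricard [NR], in the form employed in [CXY, XXY]. The division into sectors is Fefferman's [Fe].

*Proof of Theorem A.* Let $\Gamma=\{-K,\dots,K\}^d$, and let $a$ be a matrix indexed by $\Gamma$. Let $a^{(i)}$ retain the entries $a_{mn}$ for which $i$ is the first index with $(m-n)\cdot u_i=|m-n|_\Omega$. It is obtained from $a$ by at most $F$ triangular truncations, so $\|a^{(i)}\|_p\le C_F\|a\|_p$.

On $a^{(i)}$, the multiplier $1_{\{|m-n|_\Omega\le R\}}$ acts as $1_{(-\infty,R]}[\,\cdot\,]$ for $H=\operatorname{diag}(m\cdot u_i)$. Theorem 3.1 and (1.1) thus give the inequality of Theorem A for the sequence of truncations $(a_{mn}1_{\{|m-n|_\Omega\le R_k\}})_k$. By homogeneity it also holds with the normalized trace.

Define
$$\mathsf A_K(x)=\big(\tau((U^m)^*xU^n)\big)_{m,n\in\Gamma},\qquad\mathsf B_K(a)=\frac1{|\Gamma|}\sum_{m,n\in\Gamma}a_{mn}U^m(U^n)^* .$$
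Both maps are unital and completely positive, and they preserve the normalized traces. So they are contractive on all the spaces $L_q$. The entry $(m,n)$ of $\mathsf A_K(x)$ is a unimodular multiple of $\widehat x(m-n)$, and $\mathsf B_K\mathsf A_K$ is a square Fejér mean.

Apply the matrix inequality to $\mathsf A_K(x)$, and then apply $\mathsf B_K$. We obtain $y_n^K\in\mathbb T^d_\theta$, with $y_0^K=0$, such that
$$\|\mathsf B_K\mathsf A_KS_{R_n}x-y_n^K\|_\infty\le\lambda,\qquad\sum_n\|y_n^K-y_{n-1}^K\|_1\le C\lambda^{1-p}\|x\|_p^p .$$
Each $S_{R_n}x$ is a polynomial, so its Fejér means converge to it in norm. Let $y_n$ be the w*-limit of $y^K_n$ along a free ultrafilter. The norms of $L_\infty$ and $L_1$ are w*-lower semicontinuous on $\mathbb T^d_\theta$, and the theorem follows. ∎

### 4.2. Variation and convergence

**Corollary 4.1.** *Let $x\in L_2(\mathbb T^d_\theta)$ and $\varepsilon>0$. There is a projection $e$ with $\tau(1-e)\le\varepsilon$ such that*
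$$\sup_R\|e(S_Rx)e\|_\infty\le C_F\,\varepsilon^{-1/2}\|x\|_2$$
*and, for all $r>2$, all $0\le t_0<\dots<t_J$ and all scalars $c_k$,*
$$\Big\|e\sum_{k=1}^Jc_k(S_{t_k}x-S_{t_{k-1}}x)\,e\Big\|_\infty\le C_{F,r}\,\varepsilon^{-1/2}\|x\|_2\,\|c\|_{\ell_{r'}} .$$
*Moreover, $S_Rx\to x$ b.a.u.*

*Proof.* We may assume $\|x\|_2^2=\varepsilon$. For $k\ge0$, Theorem A gives a sequence $(y^k_n)_n$ within $2^{-k}$ of $\mathbf Sx$ whose differences $d_n^k$ satisfy
$$\|z_k\|_1\le C2^k\varepsilon,\qquad z_k=\sum_n\big(|d_n^k|+|(d_n^k)^*|\big).$$
Let $e$ be the infimum over $k$ of the spectral projections of $z_k$ for the intervals $[0,2C(k+1)^22^k]$. Then $\tau(1-e)\le\varepsilon$.

Let $\xi$ be a unit vector in the range of $e$. For any bounded operator $d$ we have $2|\langle d\xi,\xi\rangle|\le\langle(|d|+|d^*|)\xi,\xi\rangle$. So the scalar sequence $\langle S_{R_n}x\,\xi,\xi\rangle$ is within $2^{-k}$ of a sequence which starts at $0$ and has total variation at most $C(k+1)^22^k$. It is therefore bounded, and it has at most $C(k+1)^24^k$ disjoint increments exceeding $2^{2-k}$. Summing over $k$ bounds its $r$-variation for $r>2$. Both inequalities follow, since the norm is at most twice the numerical radius.

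The tails of each series $z_k$ decrease to $0$ in $L_1$. By Chebyshev's inequality there is a projection $e'$, with $\tau(1-e')\le\varepsilon$, such that the compressions of these tails by $e'$ tend to $0$ in norm for every $k$. Then $e'(S_Rx)e'$ is Cauchy in $L_\infty$. Its limit is $e'xe'$, because $S_Rx\to x$ in $L_2$. ∎

Recall that $H_2^\alpha(\mathbb T^d_\theta)$ consists of the $x$ with $\sum_m(1+|m|^2)^\alpha|\widehat x(m)|^2<\infty$.

**Corollary 4.2.** *If $\alpha>0$ and $x\in H_2^\alpha(\mathbb T^d_\theta)$, then $R^\alpha(x-S_Rx)\to0$ b.a.u.*

*Proof.* Apply Corollary 4.1 to $w=\sum_m|m|_\Omega^\alpha\widehat x(m)U^m$, and use
$$R^\alpha(x-S_Rx)=\alpha\int_1^\infty(S_{tR}w-S_Rw)\,t^{-\alpha-1}\,dt .\qquad∎$$

The next statement is the strong $L_p$ inequality for the $p$-variation, to which it reduces when $\theta=0$.

**Corollary 4.3.** *For $2<p<3$,*
$$\int_0^\infty\lambda^{p-2}\operatorname{Var}_\lambda(\mathbf Sx)\,d\lambda\le C_{F,p}\|x\|_p^p .$$

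*Proof.* By (1.1) and Theorem A,
$$\operatorname{Var}_\lambda(\mathbf Sx)\lesssim\lambda^{-1}\tau\big(|x|^21_{(\lambda,\infty)}(|x|)\big)+\lambda^{-2}\tau\big(|x|^31_{[0,\lambda]}(|x|)\big).$$
Integrate in $\lambda$. ∎

### 4.3. Sharpness

Let $x=\sum_{k=1}^nU_1^k$, and let $\lambda$ be an integer with $1\le\lambda\le n/8$. By taking the conditional expectation onto the algebra generated by $U_1$, we may compute $\operatorname{Var}_\lambda(\mathbf Sx)$ in $L_\infty(\mathbb T)$.

If $|t|\le1/(8\lambda)$, any $8\lambda$ consecutive terms $e^{ikt}$ have a sum of modulus at least $7\lambda$. On this set, therefore, the partial sums have at least $\lfloor n/8\lambda\rfloor$ disjoint increments of size at least $7\lambda$. Hence
$$\operatorname{Var}_\lambda(\mathbf Sx)\gtrsim n/\lambda=\|x\|_2^2/\lambda .$$
So the case $p=2$ of Theorem A is sharp for all these $\lambda$ at once, and Corollary 4.3 fails at $p=2$.

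For $1<p<2$ we have $\|x\|_p^p\approx n^{p-1}$. Taking $\lambda=1$ shows that both Theorem A and Theorem B fail for such $p$.

## 5. The link with classical Fourier series

In this section we prove Theorem B. The case $p=2$ is contained in Theorem A, and the case $p>2$ follows by a good-$\lambda$ argument. We write $\mathbb T=\mathbb R/2\pi\mathbb Z$, with normalized measure, and $\mathcal M$ for the uncentered Hardy–Littlewood maximal operator. Note that
$$N_{\lambda+\mu}(f+g)\le N_\lambda f+N_\mu g .$$

Let $f$ be a trigonometric polynomial. Multiplication by a character does not change $N_\lambda f$, so we may assume that $f$ has positive spectrum. If $(y_n)$ is within $\lambda/4$ of $\mathbf Sf$, then $\frac\lambda2N_\lambda f\le\sum_n|y_n-y_{n-1}|$ almost everywhere. Theorem A with $d=1$ gives
$$\lambda^2\int_{\mathbb T}N_\lambda f\lesssim\|f\|_2^2.\tag{5.1}$$
For general $f$ we have $N_\lambda f\le\liminf_KN_\lambda(S_Kf)$. So (5.1) holds on all of $L_2$. Since the $S_K$ are uniformly bounded on $L_p$, it also suffices to prove Theorem B for polynomials.

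For an arc $J$, put $m_J=\inf_J\mathcal M(|f|^2)$.

**Lemma 5.1.** *If $f\in L_2$ vanishes on $3J$ and $t,t'\in J$, then*
$$N_{6\lambda}f(t)\le N_\lambda f(t')+C\lambda^{-2}m_J .$$

*Proof.* Let $k(y)=(1-e^{-iy})^{-1}$ and
$$u_t(n)=\int_{\mathbb T}f(y)\,e^{in(t-y)}\,k(t-y)\,dy .$$
Then $u_t(n)-u_t(n-1)=\widehat f(n)e^{int}$. Put $u=u_{t'}$ and $h=t-t'$, and write $u_t=v+w$ with $v(n)=e^{ihn}u(n)$.

For $y\notin3J$ we have $|k(t'-y)|\lesssim|t-y|^{-1}$ and $|k(t-y)-k(t'-y)|\lesssim|J|\,|t-y|^{-2}$. Parseval's identity gives
$$\|u\|_{\ell_2}^2+\|w\|_{\ell_2}^2\lesssim m_J/|J|,\qquad\|w-w(\cdot-1)\|_{\ell_2}^2\lesssim|J|\,m_J .$$

We first count the jumps of $w$. The function $\Psi(z)=|z|z$ satisfies
$$\tfrac12|z-z'|^2\le|\Psi(z)-\Psi(z')|\le(|z|+|z'|)\,|z-z'| .$$
So the number of disjoint increments of $w$ exceeding $\lambda$ is at most
$$2\lambda^{-2}\sum_n|\Psi(w(n))-\Psi(w(n-1))|\lesssim\lambda^{-2}m_J .$$

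Next consider disjoint intervals $(m,n]$ with $|v(n)-v(m)|>5\lambda$. At most $N_\lambda f(t')$ of them contain an increment of $u$ exceeding $\lambda$. On each of the others, $|u(j)-u(m)|\le\lambda$ throughout, and
$$|u(m)|\min\big(2,|h|(n-m)\big)>4\lambda .$$
Hence $|u(m)|>2\lambda$ and $|u(j)|\ge|u(m)|/2$ on the interval. It follows that $|h|\sum_{m<j\le n}|u(j)|^2\ge2\lambda^2$. The number of these intervals is therefore $\lesssim\lambda^{-2}|J|\,\|u\|_{\ell_2}^2\lesssim\lambda^{-2}m_J$. ∎

*Proof of Theorem B.* Let $q=p/2>1$, let $f$ be a polynomial, and put $G_\lambda=\lambda^2N_\lambda f$. Then $G_\lambda\le(\sum_k|\widehat f(k)|)^2$, so $A=\sup_\lambda\|G_\lambda\|_q$ is finite.

Let $J$ be an arc and $f_1=f1_{3J}$. Lemma 5.1, applied to $f-f_1$ at level $2\lambda$, gives for $t,t'\in J$
$$N_{13\lambda}f(t)\le N_\lambda f_1(t)+N_\lambda f_1(t')+N_\lambda f(t')+C\lambda^{-2}m_J .$$
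Average over $t'$, and use (5.1) for $f_1$. We get
$$\lambda^2N_{13\lambda}f(t)\le\lambda^2N_\lambda f_1(t)+\frac1{|J|}\int_JG_\lambda+C_1m_J.\tag{5.2}$$

We claim that, for small $\gamma>0$ and all $s>0$,
$$\big|\{\lambda^2N_{13\lambda}f>4s,\ \mathcal M(|f|^2)\le\gamma s\}\big|\le C\gamma\,\big|\{\mathcal MG_\lambda>s\}\big|.\tag{5.3}$$
If $s<\int G_\lambda$, the set on the left is empty, by (5.1) and the inequality $\mathcal M(|f|^2)\ge\|f\|_2^2$.

Otherwise, take the maximal dyadic arcs $J$ on which $G_\lambda$ has average greater than $s$. These averages are at most $2s$. Outside the arcs, $\lambda^2N_{13\lambda}f\le G_\lambda\le s$ almost everywhere. If $J$ meets the set on the left of (5.3), then $m_J\le\gamma s$. By (5.2), the part of that set in $J$ lies in $\{\lambda^2N_\lambda f_1>s\}$, provided $C_1\gamma\le1$. By (5.1) it has measure at most $C\gamma|J|$. This proves (5.3).

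Integrate (5.3) against $s^{q-1}ds$, use the maximal theorem, and take the supremum over $\lambda$. We obtain
$$A^q\le C_q\gamma A^q+C_{q,\gamma}\|f\|_p^p .$$
Choosing $\gamma$ small gives $A\le C_p\|f\|_p^2$. The failure for $p<2$ was shown in Section 4.3. ∎
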